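# The Kodaira dimension of a projective threefold is a symplectic invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We define a Kodaira dimension for closed symplectic manifolds of every dimension, and show that it is invariant under deformations, blow-ups and blow-downs. It agrees with Li's invariant on 4-manifolds and with the holomorphic Kodaira dimension on every smooth projective threefold. In particular, symplectic deformation equivalent projective threefolds have the same Kodaira dimension. They also have the same canonical volume. The main geometric step is a closed formula for a Gromov–Witten invariant attached to a terminal threefold singularity.

## 1. Introduction

The Kodaira dimension of a symplectic 4-manifold is defined through its minimal model, and it agrees with the holomorphic one on Kähler surfaces [Li, DZ]. In higher dimensions the holomorphic Kodaira dimension κ is not a diffeomorphism invariant [Ra]. Li and Zhang [LZ, §2.2.3] conclude that an extension must depend on further structure, such as a symplectic form. Li and Ruan [LR] proposed a definition for minimal symplectic 6-manifolds. They left open its consistency and the existence of minimal models.

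A deformation invariant extension of κ can exist only if the following question has a positive answer.

**Question** (see [Wu, Question 1.1]). Let X and X′ be smooth complex projective varieties whose Kähler forms are symplectic deformation equivalent. Is κ(X) = κ(X′)?

For threefolds the following was known.

- Uniruledness is a symplectic invariant, by Kollár [Ko] and Ruan [Ru2]. This settles the case κ = −∞. Rational connectedness is also invariant, by Tian [Ti].
- Wu [Wu] answered the question when both threefolds are iterated point blow-ups of smooth minimal models. He deduced the case where the canonical class is divisible by two.

The general case involves curve contractions, flips and singular minimal models. We settle it.

Call two closed symplectic manifolds *symplectically birational* if they are related by symplectomorphisms, deformations, and symplectic blow-ups and blow-downs. For a threefold, write vol(X) = lim sup 6h⁰(mK_X)/m³.

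**Theorem A.** *If two smooth complex projective threefolds X and X′ are symplectically birational, then*

$$\kappa(X)=\kappa(X'),\qquad \operatorname{vol}(X)=\operatorname{vol}(X').$$

*If they are symplectic deformation equivalent and not uniruled, their minimal model programs also contract the same number of divisors.*

The proof constructs an invariant that requires no minimal model.

**Theorem B.** *Closed connected symplectic 2n-manifolds, n ≥ 2, have an invariant κˢ ∈ {−∞, 0, …, n} with the following properties.*

1. *It is a symplectic birational invariant.*
2. *It equals −∞ exactly on the symplectically uniruled manifolds.*
3. *For n = 2 it is Li's Kodaira dimension.*
4. *For every smooth projective threefold, κˢ = κ.*
5. *If a projective manifold of any dimension is birational to a projective manifold with nef canonical class, then κˢ is the numerical dimension of that class.*
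6. *It is additive on products whose factors are Riemann surfaces (with their usual κ), symplectic 4-manifolds, or varieties as in (5).*

We do not settle the Question in complex dimension at least four when the minimal models are singular.

**Method.** We use the curve classes that no rational curve detects to locate the canonical class of the minimal model inside quantum cohomology. The blow-up theorem of Iritani [Ir] and Cai [Cai] makes this construction birationally invariant. Using that theorem to build birational invariants is an idea of Katzarkov, Kontsevich, Pantev and Yu [KKPY]. The deformation case of Theorem A needs only Iritani's projective version.

We may then compute on a resolution of the minimal model. The difficulty is to show that every exceptional divisor is detected by Gromov–Witten invariants. This follows from Theorem 4.2, which extends Ruan's detection of extremal rays [Ru1] to contractions of singular threefolds. Its proof uses the fact that passing through a terminal point lowers the index of a curve; compare [McL].

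## 2. The invariant

### Conventions

Let (M, ω) be closed and connected, of dimension 2n ≥ 4, and let K = −c₁(M). We use even cohomology with complex coefficients, and take curve classes modulo torsion. The point class is written pt.

All Gromov–Witten invariants ⟨…⟩_β have genus zero. The algebraic and symplectic invariants agree [Si]. Besides the usual axioms and Gromov compactness, we use the following standard facts.

- **(G1)** Suppose that, for some tame J, all stable maps of class β lie in a subvariety or an open set on which γ restricts to zero. Then every invariant of class β with an insertion γ vanishes, with or without descendants.
- **(G2)** Suppose the one-pointed stable maps of class β with marked point on a cycle C are finitely many regular simple spheres, cut out transversally. Then ⟨[C]⟩_β is their signed count.
- **(G3)** Suppose J is generic among structures fixed outside an open set U. Then the simple spheres meeting U are regular, and their evaluation maps are transverse to any given submanifolds [MS, Chapter 3]. For n = 3, such spheres with l marked points form a space of real dimension 2c₁(β) + 2l.

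The manifold M is *uniruled* if some invariant with β ≠ 0 and a point insertion is nonzero. This is a symplectic birational property [HLR].

The big quantum product is defined by

$$(a*b,c)=\sum_{\beta,l}\frac{Q^\beta}{l!}\langle a,b,c,\tau,\dots,\tau\rangle_\beta ,$$

with l copies of a formal variable τ ∈ H^{ev}(M). Its structure constants generate a ℂ-algebra R_M of formal series. This algebra is a domain and is unchanged by deformations of ω. Let 𝕂 be its fraction field, and put QH = H^{ev}(M) ⊗ 𝕂.

### Definition

Suppose M is not uniruled. Then a ∗ pt = a ∪ pt for all a. Hence

$$\mathfrak n:=H^{\ge2}(M)\otimes\mathbb K$$

is the annihilator of pt, and is an ideal of QH. Powers of 𝔫 and of its elements refer to the quantum product, and 𝔫⁰ = QH.

Call γ ∈ H^{2n−2}(M) **inert** if a ∗ γ = a ∪ γ for all a. By the divisor equation, this means that all primary invariants with β ≠ 0 and an insertion γ vanish. Let 𝒫(M) be the complex vector space of inert classes. Then

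$$\mathfrak p:=(\mathcal P(M)\oplus\mathbb C\,\mathrm{pt})\otimes\mathbb K$$

is also an ideal.

A **canonical lift** is an element k ∈ 𝔫 such that

$$k*\mathfrak n^{\,n-2}\subset\mathfrak p,\qquad k*\gamma=(K\cdot\gamma)\,\mathrm{pt}\quad\text{for all }\gamma\in\mathcal P(M).\tag{2.1}$$

**Definition 2.1.** Put κˢ(M) = −∞ if M is uniruled. Otherwise:

- κˢ(M) = 0 if K·γ = 0 for every inert γ.
- If K·γ ≠ 0 for some inert γ, then κˢ(M) is the largest j ∈ {2, …, n} such that kʲ ∗ 𝔫^{n−j} ≠ 0 for some canonical lift k. If there is no such j, then κˢ(M) = 1.

The choice of lift does not matter. If k and k′ are lifts, then k − k′ annihilates 𝔭, and hence annihilates k ∗ 𝔫^{n−2} and k′ ∗ 𝔫^{n−2}. So (kʲ − k′ʲ) ∗ 𝔫^{n−j} = 0 for j ≥ 2.

Since 𝔫 ∗ 𝔭 ⊂ 𝕂 pt, a lift also determines an element v(M) ∈ 𝕂 by

$$k^n=v(M)\,\mathrm{pt}.$$

The conditions (2.1) are linear equations on k. Thus all these notions are unchanged by extending the field 𝕂.

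**Lemma 2.2.** *Suppose K·β ≥ 0 for every class β with a nonzero invariant. Let ν be the largest integer for which the cup power K^ν is nonzero, and suppose K^ν·ω^{n−ν} ≠ 0. Then κˢ(M) = ν.*

*Proof.* The dimension formula shows that M is not uniruled, that 𝒫(M) = H^{2n−2}(M), and that H^{≥2i} ∗ H^{≥2j} ⊂ H^{≥2i+2j}. So k = K is a canonical lift.

Only classes with K·β = 0 contribute to the term of degree 2i + 2j in such a product. By the divisor equation, K ∗ a = K ∪ a modulo higher degree. Hence kʲ ∗ 𝔫^{n−j} = 0 for j > ν. On the other hand, k^ν ∗ ω^{n−ν} has nonzero constant term in Q. ∎

## 3. Birational invariance

Let φ: M̃ → M be the blow-up along a connected symplectic submanifold S of real codimension 2m ≥ 4. Let D be the exceptional divisor.

The quantum D-module QDM(M) is H^{ev}(M) with coefficients in power series in Q, τ and z. It carries the connection

$$\nabla_\xi=\partial_\xi+z^{-1}\xi*.$$

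Here ξ is either a coordinate direction in τ, or a class in H² acting by ∂_ξ Q^β = (ξ·β)Q^β. We will not need the z-direction.

Put Λ = ℂ[q^{±1/(2m−2)}][[Q, τ̃]], where τ̃ is the variable for M̃. Identify the Novikov monomial of a class β on M̃ with Q^{φ_*β} q^{−D·β}.

**Theorem 3.1** ([Ir, Theorems 1.1 and 5.18, Corollary 1.2]; the construction is extended to symplectic blow-ups in [Cai]). *There is a formally invertible change of variables τ̃ ↦ (τ, ς₁, …, ς_{m−1}) whose differential is an isomorphism of quantum algebras over Λ,*

$$\theta:QH(\widetilde M)\longrightarrow QH(M)_\tau\times\prod_j QH(S)_{\varsigma_j}.$$

*It is covered by an isomorphism over Λ[[z]], preserving connections and Poincaré pairings,*

$$\Psi:\mathrm{QDM}(\widetilde M)\longrightarrow\tau^*\mathrm{QDM}(M)\oplus\bigoplus_j\varsigma_j^*\mathrm{QDM}(S).$$

*Write Ψ_M for the first component. At Q = τ̃ = 0:*

- *τ and Ψ_M(φ\*α) − α, for α ∈ H^{ev}(M), involve only negative powers of q;*
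- *the H⁰-component of each ς_j is a nonzero multiple of q^{1/(m−1)}.*

The substitutions R_M → Λ and R_{M̃} → Λ are injective. For the second this is clear. For the first, the coefficient of Q^β in an element of R_M is e^{β·τ} times a polynomial in τ. A term of lowest ω-area survives the substitution, because the change of variables is invertible at Q = 0. We may therefore compute the invariants of both manifolds over the fraction field of Λ.

**Proposition 3.2.** *Suppose M, and hence M̃, is not uniruled. Then 𝒫(M̃) = φ\*𝒫(M). Moreover θ(pt) = (pt, 0), and θ(φ\*γ) ≡ (γ, 0) modulo pt for every γ ∈ 𝒫(M).*

*Proof.* Let τ̃⁰ and τ⁰ be the H⁰-coordinates. Call a section *flat* if it is killed by ∇ − z⁻¹dτ̃⁰. We begin with two observations.

**(a)** *A flat section of ς_j\*QDM(S) is zero. The same holds modulo Q.*

Write the connection along q∂_q as q∂_q + z⁻¹C. At Q = τ̃ = 0, the operator C is cup product with a class whose H⁰-component is a unit. So C is invertible. But C kills the lowest z-coefficient of a flat section.

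**(b)** *Let u be a flat section of QDM(M̃), of τ\*QDM(M), or of the quotient of either by pt. If u₀ = u|_{Q=0} is independent of z, then u = u₀.*

Use the derivation ∂Q^β = (ω·β)Q^β. The connection along it is ∂ + z⁻¹C, where C = ΣC_βQ^β is independent of z. The term C₀ is cup product with φ\*ω or ω, so it is nilpotent. Let β ≠ 0 have least area among the classes with u_β ≠ 0. Then

$$(\omega\cdot\beta+z^{-1}C_0)\,u_\beta=-z^{-1}C_\beta u_0 .$$

So u_β contains only negative powers of z, which is impossible.

*The point class.* The section pt of QDM(M̃) is flat. By (a), Ψ(pt) = (p, 0) for some flat section p.

Modulo Q, the product on M is the cup product. The lowest z-coefficient of p is then a nonzero class killed by d(τ − τ̃⁰). Hence dτ⁰ = dτ̃⁰ modulo Q.

Let τ⁺ be the part of τ of positive degree. It follows that e^{τ⁺/z}p|_{Q=0} is independent of q and τ̃. By the normalization in Theorem 3.1 it equals pt. So p|_{Q=0} = pt, and (b) gives p = pt. Flatness of p now gives dτ⁰ = dτ̃⁰ to all orders.

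*Curve classes.* Work modulo pt. On either manifold, a class of degree 2n − 2 is inert exactly when it is a flat section modulo pt. This uses the identity (a ∗ γ, 1) = (a, γ).

Let γ ∈ H^{2n−2}(M). It restricts to zero on S. Curves in a class β with φ_*β = 0 can be confined to a tubular neighbourhood of D. So by (G1), φ\*γ is flat modulo Q. The argument just given for pt shows that

$$\Psi(\varphi^*\gamma)|_{Q=0}\equiv(\gamma,0).$$

If γ is inert, apply (b) to Ψ⁻¹(γ, 0). If φ\*γ is inert, apply (a) and (b) to Ψ(φ\*γ). In either case Ψ(φ\*γ) ≡ (γ, 0), and both classes are inert.

Every inert class γ̃ on M̃ is a pullback. Indeed, let f be the class of a line in a fibre of D → S. Counting these lines gives ⟨γ̃, (−D)^{m−1}⟩_f = γ̃·D. Hence γ̃·D = 0, which means that γ̃ ∈ φ\*H^{2n−2}(M).

*From Ψ to θ.* Compatibility with the connections gives Ψ(a)|_{z=0} = θ(a) ∗ e, where e = Ψ(1)|_{z=0} is a unit. Compatibility with the pairings gives (pt, e_M) = 1, so e_M ∈ 1 + 𝔫. Multiplication by e_M therefore fixes pt, and fixes inert classes modulo pt. This proves the statements about θ. ∎

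**Proof of Theorem B, except (4).** Part (2) holds by definition.

For (1), deformation invariance is clear. For a blow-up, Proposition 3.2 shows that θ carries the ideals 𝔫 and 𝔭 of M̃ to

$$\mathfrak n\times\prod_jQH(S)\qquad\text{and}\qquad\mathfrak p\times0 .$$

Also K_{M̃}·φ\*γ = K_M·γ. So θ identifies the canonical lifts on M̃ with the elements (k, 0), where k is a canonical lift on M. This proves (1).

The same argument shows that dim 𝒫 is a symplectic birational invariant. So is the property that v is defined and equals a given complex number.

By weak factorization [AKMW], birational projective manifolds are symplectically birational. So (5) follows from (1) and Lemma 2.2.

For (3), the uniruled 4-manifolds are the rational and ruled ones [LR, §4]. Let M be minimal and not of this kind. By adjunction, a simple J-sphere C with K·C < 0 is either an exceptional sphere or has C² ≥ 0. The first is excluded by minimality. The second is excluded because K or 2K has a J-holomorphic representative [LZ, §3.1]. So Lemma 2.2 applies, and it gives Li's invariant [LZ, §2.2].

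For (6), a product with a uniruled factor is uniruled. Otherwise, use (1) to replace each factor by its smooth minimal model, and use a product almost complex structure. All spheres then have K·β ≥ 0. If ν is the sum of the Kodaira dimensions of the factors, then K^{ν+1} = 0 and K^ν·ω^{n−ν} > 0. Apply Lemma 2.2. ∎

## 4. Counting curves at a terminal singularity

We use the explicit resolution of terminal singularities.

**Theorem 4.1** (J. A. Chen [Ch], building on Kawamata [Ka] and Hayakawa [Ha]). *Let Z be a projective threefold with terminal singularities. There is a sequence of projective terminal threefolds*

$$W=Y_\ell\to\cdots\to Y_0=Z$$

*with W smooth. Each step Y → Y′ contracts a prime divisor E to a singular point p and is an isomorphism elsewhere. Its discrepancy is 1/r, where r is the index of p.*

*Each step is analytically a weighted blow-up of the following form.*

- *The germ (Y′, p) is {f₁ = ⋯ = f_c = 0}/μ_r ⊂ A₀ := ℂ^{c+3}/μ_r. The action is diagonal, the f_j are semi-invariant, and the action on {f = 0}∖{0} is free.*
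- *Y is the strict transform in the toric blow-up A → A₀ given by a primitive vector w = (w₁, …, w_{c+3}) of the lattice of A₀, with all rw_i ∈ ℤ_{>0}.*
- *The w-initial forms of the f_j define a reduced complete intersection. They cut out E in the exceptional divisor D of A → A₀.*

Fix one step Y → Y′, and let d_j be the w-order of f_j. Let π: W → Y be the composite of the later steps. It is an isomorphism over Y_reg, and its exceptional locus is a union of prime divisors G. Let Ẽ ⊂ W be the strict transform of E.

Let ℬ be the set of curve classes β on W such that

- −π\*K_Y·β = 1,
- G·β = 0 for every G, and
- β has degree zero on the pullback of a fixed ample divisor of Y′.

These conditions fix the degree of β on an ample divisor of W. So the sum below is finite.

**Theorem 4.2.** *If γ ∈ H⁴(W) satisfies γ·G = 0 for every G, then*

$$\sum_{\beta\in\mathcal B}\langle\gamma\rangle_\beta=n_E\,(\gamma\cdot\widetilde E),\qquad 
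n_E=(-1)^{r-1}\,\frac{(r-1)!\,\prod_j(rd_j)!}{\prod_i(rw_i)!}\neq0 .$$

For the quotient singularity (1/r)(1, a, r − a), the formula gives a signed rational Catalan number, (−1)^{r−1}(1/r)·binom(r, a). For r = 2 this is −1. For the ordinary blow-up of xy = zt, or of xy = z² + t³, it gives 2. These three values agree with [Wu, §3], where the last one is conditional.

We need one elementary inequality. Write J₀ for the integrable complex structure.

**Lemma 4.3.** *Let π: W → Y be as above, for any Y = Y_i. Let J equal J₀ near the exceptional locus, and let u be a J-sphere not contained in that locus. Then c₁(u) ≤ −π\*K_Y·u, with equality only if u misses the exceptional locus.*

*Proof.* Since Y is terminal, K_W = π\*K_Y + Σa_G G with every a_G > 0. Apply positivity of intersections. ∎

### Proof of Theorem 4.2

We express the left side as a count of perturbed spheres in Y_reg. That count survives when the f_j are replaced by nearby general polynomials. It can then be evaluated by the toric mirror theorem.

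**Step 1. The local model.**

If an initial form has a linear term, use the corresponding equation to eliminate a variable. We may thus assume that none has one. The initial forms then generate a radical ideal containing no coordinate function. So E meets the open torus orbit of D.

At a general point of E, the variety A is smooth and Y meets D transversally. Adjunction gives

$$\sum_iw_i-\sum_jd_j-1=\frac1r.\tag{4.1}$$

Put δ = −D/r. Near E, this rational cohomology class restricts to −K_Y.

In homogeneous coordinates (x, s) on A, with D = {s = 0}, the equations of Y are

$$F_j=s^{-d_j}f_j(s^{w_1}x_1,\dots,s^{w_{c+3}}x_{c+3}).$$

In an orbifold chart of A they define a complete intersection. Outside codimension two, it is smooth and the group of the chart acts freely on it. Hence it is normal. By purity of the branch locus, its quotient map to Y is étale over Y_reg. So along Y_reg the variety A is smooth, and the F_j cut out Y transversally.

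**Step 2. General equations.**

For large ν, let Δ_{j,ν} be the set of monomials of degree at most ν and weight at least d_j that have the same character as f_j. Choose a general linear combination f_{j,ν} of these monomials, close to the truncation of f_j.

We can arrange that the corresponding equations F_{j,ν} converge to F_j over a fixed small closed ball 𝔹 ⊂ A₀. Let Y_ν ⊂ A be their zero set. By Step 1, Y_ν converges smoothly to Y near each compact subset of Y_reg over 𝔹.

Let A⁽²⁾ be the union of the torus orbits of A of codimension at least two. For large ν, we claim that

$$\dim_{\mathbb C}(Y_\nu\cap A^{(2)})\le1\quad\text{over }\mathbb B.\tag{4.2}$$

Inside D, this follows by semicontinuity from the same bound for E. Outside D, consider a nonzero torus orbit O ⊂ ℂ^{c+3} of dimension at most c + 1. There are two cases.

- Suppose μ_r acts freely on O. Then each Δ_{j,ν} contains a monomial that does not vanish on O. So the c general equations cut O in dimension at most one.
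- Otherwise {f = 0} meets the closure Ō only at the origin. Then {f_ν = 0} ∩ Ō misses the boundary of the ball for large ν, so it is finite inside the ball.

This proves (4.2).

**Step 3. A cycle and an almost complex structure.**

Choose a small coordinate ball B ⊂ Y_reg∖A⁽²⁾ about a general point of E. Choose a closed holomorphic disc Γ ⊂ B that meets E once, transversally, at its centre.

The link of p has finite fundamental group. So ∂Γ bounds a rational 2-chain Σ in Y∖E over 𝔹. Put C = Γ − Σ. Fix a compact neighbourhood 𝒩 of D in A that lies over the interior of 𝔹 and is disjoint from Σ.

For large ν, a holomorphic projection identifies B with a ball in Y_ν. We transport C to a nearby cycle C_ν = Γ − Σ_ν in Y_ν. By (4.2) we may take it disjoint from A⁽²⁾. It satisfies C_ν·D = 1, and Σ_ν misses 𝒩.

Choose a projective toric compactification Ā₀ of A₀, and let Ā be its weighted blow-up. Let h be the pullback of a very ample class on Ā₀. Embed Ā in a projective space ℙ by a positive combination of h and δ.

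Call a nonconstant genus-zero stable map with image in Ā **small** if it has h-degree zero and δ-degree at most one. Holomorphic small maps lie in D. By Gromov compactness:

(∗) For any almost complex structure on ℙ sufficiently close to the standard one, all small maps lie in the interior of 𝒩.

On such a map, every nonconstant component has h-degree zero, and hence positive δ-degree.

Now let J be a small generic perturbation of J₀. We take it supported in a smaller ball of B whose interior contains Γ. It defines almost complex structures on W, on Y_reg and on the smooth part of Y_ν.

We can extend these structures to ℙ. Take holomorphic product coordinates B × 𝔻 about the ball in Y or Y_ν, where 𝔻 is a polydisc, and cut off the perturbation in the 𝔻-direction. The extensions for Y_ν converge smoothly to the extension for Y. So Gromov compactness in ℙ applies to J-curves in these possibly singular varieties, also as ν → ∞. We take J so close to J₀ that (∗) holds for Y and for all large ν.

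**Step 4. The count on W.**

Let 𝒮 be the set of one-pointed small J-maps to Y with marked point on Γ.

Take such a map. Choose a nonconstant component meeting Γ, and let u be the underlying simple sphere. It lifts to a sphere ũ in W. Since Γ has real codimension four, (G3) gives c₁(ũ) ≥ 1. By Lemma 4.3,

$$1\le c_1(\tilde u)\le\delta\cdot u\le1 .$$

So equality holds throughout. The map therefore consists of the single simple sphere u, which has δ·u = 1 and lies in Y_reg. Thus 𝒮 is compact, regular and zero-dimensional. Let #𝒮 be its signed count.

All J₀-curves with class in ℬ lie in Ẽ ∪ ⋃G. A class in H⁴ of this union is determined by its degrees on the components. So γ − (γ·Ẽ)[C] restricts to zero there, and (G1) gives

$$\langle\gamma\rangle_\beta=(\gamma\cdot\widetilde E)\,\langle[C]\rangle_\beta\qquad(\beta\in\mathcal B).$$

If J is close enough to J₀, every J-curve with class in ℬ projects to a small map in 𝒩. The ones meeting C are therefore the lifts of the elements of 𝒮. Conversely, each such lift has class in ℬ. By (G2),

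$$\sum_{\beta\in\mathcal B}\langle\gamma\rangle_\beta=(\gamma\cdot\widetilde E)\,\#\mathcal S.\tag{4.3}$$

**Step 5. Transfer to general equations.**

Define 𝒮_ν in the same way for Y_ν, using a perturbation J′ close to J. If ν → ∞ and J′ → J, any sequence of elements of the sets 𝒮_ν has a subsequence converging to an element of 𝒮.

Those elements are regular spheres in Y_reg, where Y_ν converges smoothly to Y. So for ν large and J′ close to J, the implicit function theorem gives a sign-preserving bijection between 𝒮_ν and 𝒮. The elements of 𝒮_ν are regular simple spheres of δ-degree one.

Fix such a ν, and take J′ generic. By (4.2) and (G3), the spheres in 𝒮_ν miss A⁽²⁾. Indeed, an extra marked point adds two real parameters, while meeting Y_ν ∩ A⁽²⁾ imposes at least four conditions.

Choose a smooth projective toric variety T → Ā whose fan refines the fan of Ā and the normal fans of the convex hulls of the Δ_{j,ν}. On T, each f_{j,ν} defines a general member of a base-point-free linear system. Call its line bundle L_j. By Bertini, these members meet in a smooth complete intersection threefold V ⊂ T.

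Over A∖A⁽²⁾, the threefold V coincides with Y_ν. So C_ν, the perturbation J′ and the spheres of 𝒮_ν all lift to V. The structure J′ is tamed by the pullback of the Kähler form of ℙ plus a small Kähler form on V.

Write D_ρ for the toric divisors of T. They include the strict transforms D and D_i of {s = 0} and {x_i = 0}. Define β₀ ∈ H₂(T, ℤ) by

$$D_i\cdot\beta_0=rw_i,\qquad D\cdot\beta_0=-r,\qquad D_\rho\cdot\beta_0=0\ \text{ for all other }\rho.$$

This class corresponds to the linear relation Σ(rw_i)e_i − rw = 0 among the ray generators. It has h·β₀ = 0 and δ·β₀ = 1, where h and δ are pulled back from Ā. The polynomial f_{j,ν} has order zero along each D_i and order d_j along D. Hence L_j·β₀ = rd_j.

Consider a nonconstant stable J′-map to V that has h-degree zero, has δ-degree at most one, and meets C_ν. The map T → Ā is an isomorphism near C_ν, so the projection to Ā is nonconstant, and hence small. By (∗) it misses Σ_ν, so it meets Γ. Therefore the map is the lift of an element of 𝒮_ν.

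Such a lift meets no toric divisors other than D and the D_i. So its class in T is proportional to β₀. Since its δ-degree is one, the class equals β₀.

Let γ′ ∈ H⁴(V) be the class of C_ν. Index the invariants of V by curve classes in T, summing over the classes of V with a given image. By (G1) and (G2) we have proved:

(∗∗) Let β ≠ 0 satisfy h·β = 0 and δ·β ≤ 1. If β ≠ β₀, every descendant invariant of V in class β with an insertion γ′ vanishes. Moreover ⟨γ′⟩_{β₀} = #𝒮.

**Step 6. Evaluation.**

Consider the H\*(V)-valued series

$$I=\sum_{\beta}Q^\beta\,\prod_\rho\frac{\prod_{l\le0}(D_\rho+lz)}{\prod_{l\le D_\rho\cdot\beta}(D_\rho+lz)}\ \prod_j\prod_{l=1}^{L_j\cdot\beta}(L_j+lz),$$

summed over the integral classes in the Mori cone of T.

The toric mirror theorem [Gi, Br] and the quantum Lefschetz theorem [CG, Co] say that zI lies on Givental's cone of V. This holds for base-point-free L_j, with no condition on c₁(V). Explicitly, let t(z) be the part of zI − z with nonnegative powers of z. Then

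$$(zI-z-t(z),\gamma')=\sum_{\beta,l}\frac{Q^\beta}{l!}\Big\langle\frac{\gamma'}{z-\psi},t(-\psi),\dots,t(-\psi)\Big\rangle_\beta ,\tag{4.4}$$

with l copies of t, and with unstable terms omitted. We compare the coefficients of Q^{β₀}z⁻¹.

On the left, the coefficient of Q^{β₀} in I is

$$\frac{D\prod_{l=1}^{r-1}(D-lz)\ \prod_j\prod_{l=1}^{rd_j}(L_j+lz)}{\prod_i\prod_{l=1}^{rw_i}(D_i+lz)} .$$

By (4.1), its H²-component is n_E D z⁻². Since γ′·D = 1, the left side of (4.4) contributes n_E.

On the right, each term comes from a decomposition β₀ = β + β₁ + ⋯ + β_l in the Mori cone. The classes β₁, …, β_l index coefficients of t, and they are nonzero because t vanishes at Q = 0. Both h and a positive combination of h and δ are nef. So every summand has h-degree zero and δ-degree between zero and one.

Suppose β = 0, so that l ≥ 2. A nonzero class that is nonnegative on all the D_ρ is positive on the big divisor h. So each β_i is negative on some D_ρ. The corresponding coefficient of t is divisible by that D_ρ. The cup product of γ′ with two such coefficients has degree at least eight, so the term vanishes.

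Suppose β ≠ 0. By (∗∗), only β = β₀ can contribute, and then l = 0. Its contribution is #𝒮.

Hence #𝒮 = n_E. Together with (4.3), this proves Theorem 4.2. ∎

## 5. Projective threefolds

Let X be a smooth projective threefold. We use the minimal model program and the abundance theorem in dimension three [KM, K+].

The variety X has κ = −∞ exactly when it is uniruled. By [Ko, Ru2], this holds exactly when it is symplectically uniruled. In that case κˢ = κ and vol(X) = 0.

Assume from now on that X is not uniruled. It has a ℚ-factorial terminal minimal model Z. The divisor K_Z is nef, its numerical dimension is κ(X), and K_Z³ = vol(X).

Let π: W → Z be the resolution of Theorem 4.1. Let E_i ⊂ W be the strict transform of the exceptional divisor of Y_i → Y_{i−1}. Then

$$K_W=\pi^*K_Z+\sum_ia_iE_i,\qquad a_i>0 .$$

**Lemma 5.1.** *Let β ≠ 0 be a class on W with a nonzero invariant. Then π\*K_Z·β = 0. Moreover, either π_\*β = 0 or c₁(β) = 0.*

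*Proof.* Let U be the preimage of a union of small closed balls about the singular points of Z. Choose J generic among structures equal to J₀ on U. Take it so close to J₀ that every J-sphere of area at most ω·β is homologous to an effective algebraic curve. This is possible by Gromov compactness.

There is a stable J-map of class β. Let u be the simple sphere underlying one of its nonconstant components. If u lies in U, then it lies in ⋃E_i, by the maximum principle. Otherwise u is regular. Then (G3), Lemma 4.3 and the nefness of K_Z give

$$0\le c_1(u)\le-\pi^*K_Z\cdot u\le0 .$$

So c₁(u) = π\*K_Z·u = 0, and u misses ⋃E_i.

The stable map is connected. Hence either all its components lie in ⋃E_i, or all its nonconstant components are of the second kind. ∎

**Proposition 5.2.** *𝒫(W) = {γ ∈ H⁴(W) : γ·E_i = 0 for all i}.*

*Proof.* Suppose γ·E_i = 0 for all i. Then γ restricts to zero on ⋃E_i. By (G1), the invariants with an insertion γ vanish in nonzero classes with π_\*β = 0. In nonzero classes with c₁(β) = 0, the primary invariants with an insertion of degree four vanish by the dimension formula and the unit axiom. By Lemma 5.1, γ is inert.

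Conversely, let γ be inert. We use descending induction on i. If γ·E_j = 0 for all j > i, then Theorem 4.2 applies to the step Y_i → Y_{i−1}. It gives 0 = n_{E_i}(γ·E_i), so γ·E_i = 0. ∎

**Proof of Theorem B(4).** Put k = π\*K_Z. By Lemma 5.1 and the divisor equation,

$$k*a=k\cup a\qquad\text{for all }a\in QH(W).$$

The class k restricts to zero on every E_i. So Proposition 5.2 gives k ∗ 𝔫 ⊂ 𝔭. It also gives k·γ = K_W·γ for every inert γ. Hence k is a canonical lift, and its quantum powers are its cup powers.

Let H be an ample class on Z. The class (π\*H)² is inert. So K_W vanishes on 𝒫(W) exactly when K_Z is numerically trivial. For j = 2 and j = 3, Poincaré duality shows that kʲ ∗ 𝔫^{3−j} ≠ 0 exactly when (π\*K_Z)ʲ ≠ 0.

Thus κˢ(W) is the numerical dimension of K_Z, and v(W) = K_Z³. By birational invariance,

$$\kappa^s(X)=\kappa(X),\qquad v(X)=\operatorname{vol}(X).\qquad∎$$

**Proof of Theorem A.** The equality of Kodaira dimensions and of volumes follows from these two identities and Section 3.

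For the last statement, write ρ for the Picard number. The classes E_i are linearly independent, and there are ρ(W) − ρ(Z) of them. Both dim 𝒫 and b₂ − ρ take the same value on X and on W. So Proposition 5.2 gives

$$\rho(X)-\rho(Z)=b_2(X)-\dim\mathcal P(X).$$

The left side is the number of divisors contracted by the minimal model program. The right side depends only on the symplectic deformation class of X. ∎
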